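\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The beta-function is a gradient]
      {The beta-function defined by Bogoliubov's recursion is a gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bogoliubov's recursion produces the counterterms of a renormalizable
field theory, and these determine a vector field on the space of
couplings, the beta-function. Wallace and Zia asked in 1974 whether,
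for the general quartic interaction of $N$ scalar fields, this vector
field is the gradient of a function with respect to a Riemannian
metric. The property has been tested through six loops. We prove it to
all orders, in dimension $4$ and in dimension $4-2\eps$, for the
beta-function completed by the rotation term of Jack and Osborn, which
is needed from five loops on. The potential and the metric are
constructed from vacuum graphs on the sphere. We also prove the
gradient property for the long-range models in dimensions one and
three.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The renormalization group entered quantum field theory together with
the removal of divergences. The counterterms computed by Bogoliubov's
recursion determine a vector field on the space of coupling constants,
the beta-function, whose flow describes changes of scale. Connes and
Kreimer recognized in the recursion a Birkhoff decomposition of Hopf
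algebra characters \cite{CK1,CK2}. The Dynkin operator then leads from
the counterterms to the beta-function \cite{EGP}, and Ebrahimi-Fard,
Manchon and Patras solved the recursion in closed form with a
noncommutative Bohnenblust--Spitzer identity \cite{EMP}. These results
apply to arbitrary characters. For that reason they cannot tell which
vector fields actually occur: every infinitesimal character is the
beta-function of some local counterterm.

This article answers the best known question of that second kind.
Consider $N$ scalar fields with a general quartic coupling $\lambda$.
Wallace and Zia \cite{WZ1,WZ2} asked whether the beta-function $B$
satisfies
\begin{equation}\label{eq:intro}
    \frac{\partial A}{\partial\lambda^I}=T_{IJ}\,B^J
\end{equation}
for some function $A$ and some \emph{symmetric}, positive definite
tensor $T$, and showed that it does through three loops. Such a formula
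excludes limit cycles and complex critical exponents. It also forces
relations, at every higher loop order, between the counterterms of
different Feynman graphs.

Jack and Osborn \cite{JO1,Os} derived an equation of the shape
\eqref{eq:intro} to all orders in dimension four. Their tensor,
however, comes with an antisymmetric part. Their equation therefore
gives a monotone function but not a gradient flow. Whether a symmetric
$T$ exists has been studied order by order, by working out the
resulting conditions and testing them on the computed counterterms,
through six loops \cite{JP,PS1,PS3}. This work also showed which vector
field is the right one. From five loops on, the usual beta-function has
to be corrected by an infinitesimal rotation of the fields, as in
\cite{JO1,FGS}. To our knowledge the symmetry of $T$ was not known in
general.

We prove that \eqref{eq:intro} holds with a symmetric $T$ to all
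orders, in dimension $4$ and in dimension $4-2\eps$
(Thm.~\ref{thm:main}). The coefficients of $A$ and $T$ do not depend on
$N$. The same property is established for the long-range models in
dimensions one and three (Thm.~\ref{thm:LR}).

The starting point is an identity for a single vacuum graph on the
sphere, obtained by one integration by parts along a conformal vector
field. It is a gradient formula for the bare coupling, and its metric
is a two-point function weighted by $1-\cos\vartheta$, with $\vartheta$
the angle between the points. In dimension one this is the mechanism of
the gradient formula of Friedan and Konechny for the boundary entropy
\cite{FK}; see also \cite{CKR}. That the sphere free energy should
provide $A$ was anticipated in \cite{GK,PS2}. The difficulty near
dimension four is that vacuum, mass and current counterterms all spoil
the identity. We remove the first by differentiating with respect to
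the unit of mass. The last only produce the rotation term. The mass
counterterms are put in a normal form, by finite redefinitions of the
kind used in \cite{Os,BKRV}. We then show that what is left of them is
\emph{quadratic} in $B$, and a quadratic error can always be absorbed
into a symmetric tensor.

All statements concern formal power series in $\lambda$. From
renormalization theory we use the locality of counterterms, and nothing
else. For the long-range models it is needed only in flat space. Near
dimension four we quote it for position-dependent couplings on the
sphere, in the form on which \cite{JO1,Os,JO2} are built
(Thm.~\ref{thm:ren}). Fermions and gauge interactions are not treated.

The article is organized as follows. Section~\ref{sec:rec} fixes the
notation and contains the absorption lemma. Section~\ref{sec:sphere}
derives the identity on the sphere, and Section~\ref{sec:LR} applies it
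to the long-range models. Section~\ref{sec:local} describes the action
of conformal transformations on renormalized couplings near dimension
four. The main theorem is proved in Section~\ref{sec:main}. Its
consequences for the renormalization group flow are drawn in the last
section.

\section{Bogoliubov's recursion and gradient vector fields}
\label{sec:rec}

Let $E$ be the space of real symmetric tensors $\lambda_{ijkl}$,
$1\le i,j,k,l\le N$, with the scalar product
$\lambda\cdot\lambda'=\lambda_{ijkl}\lambda'_{ijkl}$. The interaction
is $\lambda(\phi)/4!$, where
$\lambda(\phi)=\lambda_{ijkl}\phi_i\phi_j\phi_k\phi_l$. The action of
$\omega\in\mathfrak{so}(N)$ on $E$ is written $\omega\lambda$. The
derivative in the direction $v\in E$ is written $\partial_v$, and for a
vector field $B$ on $E$ we set $B'(v):=\partial_vB$.

By a \emph{tensor} we mean a formal power series in $\lambda$ whose
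terms are contractions of copies of $\lambda$ along graphs, possibly
with free indices. The coefficients are germs of meromorphic functions
at $\eps=0$, real for real $\eps$ and independent of $N$. Tensors are
$O(N)$-equivariant. A tensor, or any other formal series, is
\emph{regular} if its coefficients have no pole at $\eps=0$. A regular
tensor with values in endomorphisms has a regular inverse as soon as
its value at $\lambda=0$ is a scalar that does not vanish at $\eps=0$.

Regularized Feynman rules form a character $\varphi$ of the Hopf
algebra of graphs. Let $R$ be the projection on the polar part at
$\eps=0$, which is a Rota--Baxter operator. The minimally subtracted
counterterms are the solution of Bogoliubov's recursion
$$
    \varphi_-=e-R\bigl(\varphi_-\star(\varphi-e)\bigr),
$$
where $e$ is the unit for the convolution product $\star$. Summing them
over graphs gives the vertex counterterm and the field renormalization,
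a symmetric matrix $Z(\lambda)$. After rescaling the field by $Z^{1/2}$
one obtains the bare coupling
$\lambda_0(\lambda)=\lambda+O(\lambda^2)$. Its higher coefficients are
polynomials in $1/\eps$ without constant term. Define the vector field
$\beta$ by
\begin{equation}\label{eq:beta}
    \partial_\beta\lambda_0=-2\eps\lambda_0 .
\end{equation}
Then $\beta=-2\eps\lambda+b(\lambda)+O(1/\eps)$, with $b$ independent
of $\eps$. The tensor $b$ is the usual beta-function. It is built from
the simple poles of $\varphi_-$, that is, from the residue of its image
under the Dynkin operator \cite{CK2,EGP}. With several fields, $\beta$
itself may have poles tangent to the orbits of $O(N)$ \cite{HT}. They
will disappear in Section~\ref{sec:local}.

We say that a regular vector field $B$ \emph{is a gradient} if there
are a regular scalar tensor $A$ and a regular symmetric bilinear form
$T$ on $E$ such that
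\begin{equation}\label{eq:grad}
    \partial_vA=T(v,B)\quad\text{for all }v\in E,
    \qquad T(v,u)=v\cdot u+O(\lambda).
\end{equation}
It is enough that $T$ be, at $\lambda=0$, a multiple of the scalar
product by a factor that does not vanish at $\eps=0$, since we can
divide $A$ and $T$ by this factor. The following observation will allow
us to neglect errors of second order in $B$.

\begin{lem}\label{lem:absorb}
Let $B$ be a regular vector field and $Q$ a regular trilinear form on
$E$. There is a regular symmetric bilinear form $T_1$, linear in $B$,
such that $T_1(v,B)=Q(v,B,B)$ for all $v$.
\end{lem}

\begin{proof}
We may assume $Q$ symmetric in its last two arguments. Set
$$
    T_1(v,u):=Q(v,u,B)+Q(u,v,B)-Q(B,v,u).
$$
This is symmetric in $v$ and $u$, and for $u=B$ the last two terms
cancel.
\end{proof}

\section{Vacuum graphs on the sphere}
\label{sec:sphere}

Let the dimension $d$ and the exponent $\Delta$ be related by
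$$
    d-4\Delta=2\eps .
$$
Two cases are of interest. In the \emph{long-range models} \cite{FMN},
$d$ is a fixed integer, here $1$ or $3$. In \emph{dimensional
regularization}, $d=4-2\eps$ and $\Delta=d/2-1$. In both cases the
propagator on the unit sphere $S^d\subset\R^{d+1}$ is
$$
    G(x,x')=c\,|x-x'|^{-2\Delta},
$$
with $c$ regular and nonzero at $\eps=0$. Graph integrals are defined
by analytic continuation, in $\Delta$ in the first case and in $d$ and
$\Delta$ in the second. In particular self-contractions vanish, and one
may integrate by parts without boundary terms.

We let the bare coupling be a function $\lambda_0:S^d\to E$ and write
\begin{equation}\label{eq:W0}
    W_0[\lambda_0]=\sum_\Gamma\frac{(-1)^n}{|\mathrm{Aut}\,\Gamma|}
    \int_{(S^d)^n}\lambda_0^\Gamma(x_1,\dots,x_n)\,G_\Gamma ,
    \qquad G_\Gamma:=\prod_{\text{edges }ij}G(x_i,x_j).
\end{equation}
The sum runs over connected $4$-regular graphs, $n$ is the number of
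vertices, and $\lambda_0^\Gamma$ is the contraction of
$\lambda_0(x_1),\dots,\lambda_0(x_n)$ along $\Gamma$.

Let $y$ be one of the coordinates of $\R^{d+1}$, restricted to the
sphere, and let $K:=\nabla y$. We write $\av{f}$ for the mean value of
$f$ on $S^d$. Then
\begin{equation}\label{eq:y}
    \nabla^2y=-d\,y,\qquad \av{y}=0,\qquad \av{y^2}=\frac1{d+1},
    \qquad \av{|\nabla y|^2}=d\,\av{y^2}.
\end{equation}
A vector field on the space of couplings is specified by the variation
it assigns to them. It acts on functionals by differentiation.

\begin{lem}\label{lem:ward}
Each term of $W_0$ is annihilated by the vector field
$\delta^0\lambda_0=K\cdot\nabla\lambda_0-2\eps\,y\,\lambda_0$.
\end{lem}

\begin{proof}
From $|x-x'|^2=2-2x\cdot x'$ one finds
$$
    (K\cdot\nabla_x+K\cdot\nabla_{x'})\,|x-x'|^2
    =-\bigl(y(x)+y(x')\bigr)\,|x-x'|^2 .
$$
Hence $\sum_iK\cdot\nabla_{x_i}G_\Gamma=4\Delta\sum_iy(x_i)\,G_\Gamma$.
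The divergence of $K$ is $-d\,y$. Integrating by parts at each vertex
gives the claim, because $4\Delta-d=-2\eps$.
\end{proof}

Let now $W$ be a functional of $\lambda:S^d\to E$ given, like $W_0$, by
rotation invariant graph integrals. For constant $\lambda$ and $v\in E$
we define a function $F$ and a symmetric bilinear form $H$ by
\begin{equation}\label{eq:FH}
    F(\lambda):=W[\lambda],\qquad
    \av{y^2}\,H(v,v):=\frac{d^2}{dt^2}\Big|_{t=0}W[\lambda+t\,y\,v].
\end{equation}
By rotation invariance, the first variation of $W$ at a constant
$\lambda$ in a direction $f(x)v$ is $\av{f}\,\partial_vF$. For a vector
field $B$ on $E$ we put
\begin{equation}\label{eq:AT}
    A_0:=d\cdot F+\partial_BF,\qquad T_0:=F''-H,
\end{equation}
where $F''$ is the Hessian of $F$. Notice that $T_0$ is symmetric.

\begin{prop}\label{prop:key}
Let $\delta\lambda=K\cdot\nabla\lambda+y\,B(\lambda)$. The coefficient
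of $t$ in $(\delta W)[\lambda+t\,y\,v]$ is
$$
    \av{y^2}\bigl(\partial_vA_0-T_0(v,B)\bigr).
$$
\end{prop}

\begin{proof}
At $\lambda+t\,y\,v$ the variation is
$y\,B+t\bigl(|\nabla y|^2v+y^2B'(v)\bigr)+O(t^2)$. Its first term
contributes $\av{y^2}H(v,B)$ to the coefficient of $t$. By \eqref{eq:y}
the second contributes
$\av{y^2}\bigl(d\,\partial_vF+\partial_{B'(v)}F\bigr)$. Finally,
$\partial_vA_0=d\,\partial_vF+\partial_{B'(v)}F+F''(v,B)$.
\end{proof}

For $W=W_0$ and $B=-2\eps\lambda_0$, Lemma~\ref{lem:ward} and
Proposition~\ref{prop:key} give $\partial_vA_0=T_0(v,B)$. For a single
graph and any of its vertices $i$, this reads
$$
    2\eps\sum_{j\ne i}\int(1-x_i\cdot x_j)\,G_\Gamma
    =(2\eps n-d)\int G_\Gamma .
$$
The right hand side does not depend on $i$, much as the period of a
primitive graph does not depend on the vertex removed from its
completion \cite{Sch}. The bare formula has poles of all orders,
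however. Our task is to obtain a regular one.

We shall need the value of $T_0$ at $\lambda=0$ for $W=W_0$. It comes
from the graph with two vertices, whose contribution to $W_0$ is
$\frac1{48}\iint\lambda_0(x)\cdot\lambda_0(x')\,G^4$. Therefore
\begin{equation}\label{eq:melon}
    T_0(v,u)\big|_{\lambda=0}
    =\frac{v\cdot u}{24}\iint(1-x\cdot x')\,G^4=\tau\;v\cdot u,
    \qquad
    \tau=\frac{c^4\,|S^d|\,\pi^{d/2}}{48\cdot2^{\,d-2-4\eps}}\,
    \frac{\Gamma(1-\frac d2+2\eps)}{\Gamma(1+2\eps)} .
\end{equation}
Here we used
$\int|x-x'|^{-2p}dx'=2^{d-2p}\pi^{d/2}\Gamma(\frac d2-p)/\Gamma(d-p)$
with $p=4\Delta-1$. For $d=1$ or $3$, the number $\tau$ is regular and
nonzero at $\eps=0$. For $d=4-2\eps$ it has a simple pole.

\section{The long-range models}
\label{sec:LR}

In this section $d=1$ or $3$. On $\R^d$, the products of the
propagators $c|x-x'|^{-2\Delta}$ are meromorphic families of
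distributions. Recall Bogoliubov's recursion in position space
\cite{Sp,DFKR}. Once the subdivergences of a graph are subtracted, its
polar part is supported where all vertices coincide. It is a derivative
of the Dirac distribution, invariant under Euclidean motions, and
homogeneous of the degree that the graph has at $\eps=0$.

For a graph with $\ell$ legs this requires $d(1-\ell/4)$ derivatives.
Invariance under $x\mapsto-x$ forces this number to be even. Since
$\ell$ is even and $d$ is odd, the only possibility is $\ell=4$, with
no derivative. Thus $Z=1$, there is no mass or vacuum counterterm, and
we have the two standard conclusions:
\begin{itemize}
\item[(a)] if $W_0^{\rm flat}$ denotes the analogue of \eqref{eq:W0} on
$\R^d$, then $W_0^{\rm flat}[\lambda_0\circ\lambda]$ is regular for
every smooth $\lambda:\R^d\to E$ with compact support;
\item[(b)] the counterterms do not depend on the unit of length, so
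that $\beta$ is regular.
\end{itemize}

\begin{thm}\label{thm:LR}
The beta-function $\beta=-2\eps\lambda+b$ of the long-range model in
dimension $1$ or $3$ is a gradient.
\end{thm}

\begin{proof}
We first show that $W[\lambda]:=W_0[\lambda_0\circ\lambda]$ is regular
for every smooth $\lambda:S^d\to E$. Let $\lambda\mapsto\lambda_t$ be
the flow of $\beta$, so that
$\lambda_0(\lambda_t)=e^{-2\eps t}\lambda_0(\lambda)$. By (b), its
coefficients are regular in $\eps$ and smooth in $t$.

Suppose that the support of $\lambda$ misses a point, and project
stereographically from that point. Let $\Omega$ be the conformal
factor. The squared distance $|x-x'|^2$ is multiplied by
$\Omega(x)\Omega(x')$ and the measure by $\Omega^d$. Each vertex thus
acquires the factor $\Omega^{d-4\Delta}=\Omega^{2\eps}$, and
$$
    W[\lambda]=W_0^{\rm flat}\bigl[\Omega^{2\eps}\,\lambda_0\circ\lambda\bigr]
    =W_0^{\rm flat}[\lambda_0\circ\tilde\lambda],\qquad
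    \tilde\lambda(x):=\lambda(x)_{t}\big|_{t=-\log\Omega(x)} .
$$
This is regular by (a).

For a general $\lambda$, the term of degree $n$ of $W$ comes from a
symmetric $n$-linear form. Choose a partition of unity so fine that any
$n$ of the supports together miss a point. Expanding the form along the
partition and polarizing, we are reduced to the previous case.

Hence $A_0$ and $T_0$, formed with $B=\beta$, are regular. By
\eqref{eq:beta} and Lemma~\ref{lem:ward}, $W$ is annihilated by
$\delta\lambda=K\cdot\nabla\lambda+y\,\beta(\lambda)$.
Proposition~\ref{prop:key} gives $\partial_vA_0=T_0(v,\beta)$, and
\eqref{eq:melon} gives the required value of $T_0$ at $\lambda=0$.
\end{proof}

\section{Conformal transformations of local couplings}
\label{sec:local}

From now on $d=4-2\eps$, and $G$ is the Green function of the conformal
Laplacian on $S^d$. A coupling that depends on the point now generates
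quadratic counterterms, so we need further sources. They are a one-form
$a_0$ with values in $\mathfrak{so}(N)$, a symmetric matrix $M_0$ and a
vector $J_0$. All sources are polynomial in the coordinates of the
sphere. The action is
$$
    \cS[\phi]=\int_{S^d}\Bigl(\tfrac12|\nabla\phi+a_0\phi|^2
    +\tfrac{d(d-2)}8|\phi|^2+\tfrac12\,\phi\cdot M_0\phi
    +\tfrac1{4!}\lambda_0(\phi)\Bigr).
$$
Let $\cW_0[\lambda_0,a_0,M_0,J_0]$ be the sum of the connected graphs
of $\int e^{-\cS+\int J_0\cdot\phi}$ with at least one vertex, and let
$\cW_{0,n}$ be its part of degree $n$ in $\lambda_0$.

Each $\cW_{0,n}$ has two symmetries. First, dimensional regularization
preserves gauge invariance. For $\omega:S^d\to\mathfrak{so}(N)$, the
functional $\cW_{0,n}$ is thus annihilated by the vector field
$$
    \cG_\omega:\quad(\lambda_0,a_0,M_0,J_0)\longmapsto
    \bigl(\omega\lambda_0,\;-\nabla\omega-[a_0,\omega],\;
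    [\omega,M_0],\;\omega J_0\bigr).
$$
Second, it is annihilated by the extension of $\delta^0$ given by
$$
    \delta^0a_0=\cL_Ka_0,\qquad
    \delta^0M_0=(K\cdot\nabla-2y)M_0,\qquad
    \delta^0J_0=\bigl(K\cdot\nabla-(\tfrac d2+1)y\bigr)J_0,
$$
where $\cL_K$ is the Lie derivative. The proof is that of
Lemma~\ref{lem:ward}. The only new term comes from the vertex
$\nabla\phi\cdot a_0\phi$, when the derivative falls on $y$. It
vanishes because $a_0$ is antisymmetric.

Let us recall the renormalization theorem with local couplings
\cite{JO1,Os,JO2}; see \cite{DS,BC} for constant couplings. It says
that the counterterms are local, covariant and independent of the unit
of mass $\mu$. We write $(\lambda,a,M,J)$ for the renormalized sources
and $D=\nabla+a$ for the covariant derivative. Tensors are evaluated at
$\lambda(x)$.

\begin{thm}[\cite{JO1,Os,JO2}]\label{thm:ren}
There are tensors $\nu$, $Z_M=1+O(\lambda)$, $h$, $k$, $q$ and a local
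functional $C[\lambda,a,M]$, all independent of $\mu$, with the
following property. If
\begin{equation}\label{eq:subst}
    \lambda_0=\lambda_0(\lambda),\qquad a_0=a+\nu(D\lambda),\qquad
    M_0=Z_M(M+\Phi),\qquad J_0=Z^{-1/2}J,
\end{equation}
where $\lambda_0(\lambda)$ and $Z$ are as in Section~\ref{sec:rec} and
\begin{equation}\label{eq:Phi}
    \Phi=h+k(D^2\lambda)+q(D\lambda,D\lambda),
\end{equation}
then $\cW_0[\mu^{2\eps}\lambda_0,a_0,M_0,J_0]+\mu^{-2\eps}C$ is regular
for every $\mu>0$, as a formal series in $(\lambda,a,M,J)$. The
coefficients of $\nu$ are polynomials in $1/\eps$ without constant
term. Every term of $\nu(D\lambda)$ and of $\Phi$ has degree at least
two in $\lambda$.
\end{thm}

Here $\nu$ and $k$ are linear, $q$ is symmetric and bilinear, and $Z_M$
is an endomorphism of the space of symmetric matrices. The term $h$ is
the curvature counterterm. The last assertion reflects the vanishing of
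self-contractions.

The substitution \eqref{eq:subst} is formally invertible and commutes
with gauge transformations. Vector fields on bare sources can therefore
be read on renormalized ones. Following \cite{JO1,JO2}, we define a
vector field $B$ on $E$ and an antisymmetric matrix $S$ by
\begin{equation}\label{eq:B}
    B=\beta-S\lambda,\qquad S=\nu(B).
\end{equation}
These equations have a unique solution, found by iteration. We shall
use the two vector fields
$$
    \delta:=\delta^0+\cG_{-yS},\qquad \cD:=\cD^0+\cG_{-S},
$$
where $S=S(\lambda(x))$, and where $\cD^0\lambda_0=-2\eps\lambda_0$
while $\cD^0$ fixes the other bare sources. The first one annihilates
every $\cW_{0,n}$. The second one is the renormalization group.

\begin{lem}\label{lem:la}
There is a tensor $\rho$ such that
$$
    \delta\lambda=K\cdot\nabla\lambda+yB,\qquad
    \delta a=\cL_Ka+y\,\rho(D\lambda),\qquad
    \cD\lambda=B,\qquad \cD a=\rho(D\lambda).
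$$
Moreover, $\delta$ and $\cD$ commute on $(\lambda,a,M)$.
\end{lem}

\begin{proof}
The formulas for $\lambda$ follow from \eqref{eq:beta}. The relation
$a_0=a+\nu(D\lambda)$ does not involve the metric, so it is compatible
with $\cL_K$. For $\delta_1:=\delta-\cL_K$ we have
\begin{align*}
    \delta_1a_0&=S\,\nabla y
      +y\bigl(\partial_{D\lambda}S+[\nu(D\lambda),S]\bigr),\\
    \delta_1(D\lambda)&=B\,\nabla y+y\,B'(D\lambda)+(\delta_1a)\lambda .
\end{align*}
Inserting these in the variation of $a_0=a+\nu(D\lambda)$ gives
$$
    \delta_1a+\nu\bigl((\delta_1a)\lambda\bigr)
    =\bigl(S-\nu(B)\bigr)\nabla y+y\,\rho_1(D\lambda)
$$
for some tensor $\rho_1$. The first term on the right vanishes by
\eqref{eq:B}, and the map $\omega\mapsto\omega+\nu(\omega\lambda)$ is
invertible. This defines $\rho$. The same computation, with $y$
replaced by $1$ and $K$ by $0$, gives $\cD a$.

The commutation on $\lambda$ is clear from the formulas. It remains to
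check it on $a_0$ and $M_0$. Put $\dot S=\partial_BS$, so that
$\cD S=\dot S$ and $\delta S=K\cdot\nabla S+y\dot S$. With
$D_0=\nabla+[a_0,\cdot\,]$ we have $\cD a_0=D_0S$ and
$\delta a_0=\cL_Ka_0+D_0(yS)$. Then $\delta\cD a_0$ and $\cD\delta a_0$
are both equal to
$$
    \cL_K(D_0S)+D_0(y\dot S)+y[D_0S,S].
$$
Likewise $\cD M_0=-[S,M_0]$, and $\delta\cD M_0$ and $\cD\delta M_0$
are both equal to $(K\cdot\nabla-2y)\cD M_0+y\,\cD^2M_0$.
\end{proof}

To compute $\delta M$, we consider the operator
$$
    \cN:=\delta-K\cdot\nabla+2y-y\,\cD
$$
on matrix-valued local expressions in the sources. By
Lemma~\ref{lem:la}, it commutes with $\cD$ and with multiplication by
functions of $\lambda$. Furthermore $\cN M_0=0$. We also introduce the
endomorphism of $E$
$$
    U(v):=(d-2)\,v+2B'(v)+\rho(v)\lambda .
$$
Its value at $\lambda=0$ is the scalar $2-6\eps$.

\begin{lem}\label{lem:N}
For any expression $\Phi$ of the form \eqref{eq:Phi}, the expression
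$\cD\Phi$ has the same form, and
$$
    \cN\Phi=y\bigl(2h-d\,k(B)\bigr)
    +\nabla y\cdot\bigl(k(U(D\lambda))+2q(B,D\lambda)\bigr).
$$
\end{lem}

\begin{proof}
Put $P(v):=B'(v)+\rho(v)\lambda$. Then $\cD(D\lambda)=P(D\lambda)$, and
$\cD(D^2\lambda)$ is the sum of $P(D^2\lambda)$ and a term bilinear in
$D\lambda$. This proves the first assertion.

The field $K$ is conformal, with $\cL_Kg=-2y\,g$ for the metric $g$.
Hence, when $\cL_K$ acts on $(\lambda,a)$ at fixed metric, the
variations of $D\lambda\cdot D\lambda$ and of $D^2\lambda$ are
$$
    (K\cdot\nabla-2y)(D\lambda\cdot D\lambda)
    \qquad\text{and}\qquad
    (K\cdot\nabla-2y)D^2\lambda+(d-2)\,\nabla y\cdot D\lambda .
$$
The remaining part $\delta_1$ of $\delta$ acts by
\begin{align*}
    \delta_1(D\lambda)&=B\,\nabla y+y\,\cD(D\lambda),\\
    \delta_1(D^2\lambda)&=-d\,y\,B+\nabla y\cdot(B'+P)(D\lambda)
       +y\,\cD(D^2\lambda),
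\end{align*}
where we used $\nabla^2y=-d\,y$. Since $\cN h=2yh$ and
$U=d-2+B'+P$, the formula follows.
\end{proof}

From $\cD M_0=-[S,M_0]$ we get $\cD(M+\Phi)=\gamma_M(M+\Phi)$, for a
tensor $\gamma_M$ that vanishes at $\lambda=0$. Therefore
\begin{equation}\label{eq:DM}
    \cD M=\gamma_MM+\Psi,\qquad
    \Psi:=(\gamma_M-\cD)\Phi
    =(\gamma_M-\partial_B)h+\kappa(D^2\lambda)+\ch(D\lambda,D\lambda),
\end{equation}
which defines the tensors $\kappa$ and $\chi$. From $\cN M_0=0$ we get
$\cN M=-\cN\Phi$. Combining the two,
\begin{equation}\label{eq:dM}
    \delta M=K\cdot\nabla M
    +y\bigl((\gamma_M-2)M+\eta+\kappa(D^2\lambda)
      +\chi(D\lambda,D\lambda)\bigr)-\nabla y\cdot\theta(D\lambda),
\end{equation}
where
\begin{equation}\label{eq:etatheta}
    \eta:=(\gamma_M-\partial_B-2)h+d\,k(B),\qquad
    \theta:=k\circ U+2q(B,\cdot\,).
\end{equation}
Finally,
$\delta J=\bigl(K\cdot\nabla-(\frac d2+1)y\bigr)J+y\,\gamma J$ for a
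matrix-valued tensor $\gamma$.

The next statement is the finiteness of the local renormalization
group; compare \cite{JO2,HT}. We include a proof.

\begin{prop}\label{prop:reg}
The tensors $B$, $\gamma$, $\rho$, $\gamma_M$, $\eta$, $\kappa$, $\chi$
and $\theta$ are regular.
\end{prop}

\begin{proof}
Let $\cW'$ be the part of $\cW_0$ that depends on $J$, taken at $\mu=1$
and written in renormalized sources. It is regular by
Theorem~\ref{thm:ren}, and $\delta\cW'=0$. Give a term of degree $n$ in
$\lambda$ and $r$ in $J$ the loop order $n+1-r/2$. The part of order
zero of $\cW'$ is the sum over trees. It is the critical value of
$\int J\cdot\phi-\cS[\phi]$, where $\cS$ is now formed with the
renormalized sources. A term of $\delta$ has order $j$ if it raises the
degree in $\lambda$ by $j$. The part of order zero is $\delta^0$, which
is regular.

Suppose that $j$ is the smallest order in which one of the tensors has
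a pole. Let $X$ be the vector field formed from the coefficients of the
highest pole in that order. Then $Xa$ is a multiple of $y$, and $XJ=uJ$
with $u=y\,\bar\gamma(\lambda)$ for some matrix $\bar\gamma$. The part
of order $j$ of the equation $\delta\cW'=0$ shows that $X$ annihilates
the sum over trees at $d=4$. At the critical point, $J$ is the
functional derivative of $\cS$. We obtain, for every $\phi$,
$$
    (X\cS)[\phi]=\int(uJ)\cdot\phi
    =\frac{d}{dt}\Big|_{t=0}\cS[\phi+t\,u^{\mathsf T}\phi].
$$

The left hand side has no term with two derivatives of $\phi$, so $u$
is antisymmetric. By gauge invariance of $\cS$, the right hand side is
then $\cG_u\cS$. The action determines $(\lambda,a,M)$, so $X=\cG_u$,
and in particular $Xa=-Du$. On the equator $y=0$ this reads
$0=-\bar\gamma\,\nabla y$. Hence $u=0$ and $X=0$.

The values of $\lambda$, $D\lambda$, $D^2\lambda$ and $M$ at a point
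are arbitrary, and so is $N$. The pole coefficient of $\theta$
therefore vanishes, as we see on the equator, and then so do all the
others. This is a contradiction.
\end{proof}

By construction, the coefficients of $B+2\eps\lambda$ are polynomials
in $1/\eps$. Being regular, they are constants. Writing $\nu_1$ for the
residue of $\nu$, we conclude that
\begin{equation}\label{eq:Bfinal}
    B=-2\eps\lambda+b(\lambda)-S_0(\lambda)\lambda,\qquad
    S_0(\lambda)=-2\nu_1(\lambda)\in\mathfrak{so}(N).
\end{equation}
This is the $B$-function of \cite{JO1,FGS}, the vector field that is
tested in \cite{PS1,PS3}. It induces the same flow on $E/O(N)$ as the
usual beta-function.

\section{The gradient formula near dimension four}
\label{sec:main}

Adding regular tensors to $h$ and $k$ amounts to a regular substitution
of $M$. Theorem~\ref{thm:ren}, and therefore
Proposition~\ref{prop:reg}, remain valid after such a change, and $B$,
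$\rho$, $U$ and $\gamma_M$ are not affected. We use this freedom to
simplify \eqref{eq:dM}.

\begin{lem}\label{lem:normal}
One can add regular tensors to $h$ and $k$ so that $\eta=0$ and
$\theta=0$. The terms of $\Phi$ still have degree at least two, and
\begin{equation}\label{eq:kappa}
    \kappa(v)=-2\chi\bigl(B,U^{-1}v\bigr).
\end{equation}
\end{lem}

\begin{proof}
The endomorphism $U$ has a regular inverse. By \eqref{eq:etatheta},
adding $-\theta\circ U^{-1}$ to $k$ makes $\theta$ vanish. Next, adding
$h_1$ to $h$ leaves $\theta$ unchanged and adds
$(\gamma_M-\partial_B-2)h_1$ to $\eta$. This operator multiplies a term
of degree $n$ by $2\eps n-2$, up to terms of higher degree. It thus has
a regular inverse, and we can make $\eta$ vanish. Neither correction
has terms of degree less than two.

Since $\theta=0$, Lemma~\ref{lem:N} shows that $\cN M=-\cN\Phi$ is a
multiple of $y$. So is $\cN\cD M=\cD\cN M$. By \eqref{eq:DM} we have
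$\cN\cD M=\gamma_M\cN M+\cN\Psi$, so $\cN\Psi$ vanishes on the equator.
Applying Lemma~\ref{lem:N} to $\Psi$ gives
$\kappa\circ U+2\chi(B,\cdot\,)=0$.
\end{proof}

\begin{thm}\label{thm:main}
The minimally subtracted beta-function \eqref{eq:Bfinal} of $N$ scalar
fields with a general quartic interaction in dimension $4-2\eps$ is a
gradient. That is, there are formal series $A$ and $T$, with
coefficients holomorphic at $\eps=0$ and independent of $N$, such that
$$
    \frac{\partial A}{\partial\lambda^I}=T_{IJ}B^J,\qquad
    T_{IJ}=T_{JI}=\delta_{IJ}+O(\lambda).
$$
In particular, the same formula holds in dimension four.
\end{thm}

\begin{proof}
We adopt the normalization of Lemma~\ref{lem:normal}. The vacuum
counterterm $C$ is not annihilated by $\delta$, so we begin by
eliminating it. By Theorem~\ref{thm:ren}, the series
$\mu^{2\eps}\cW_0[\mu^{2\eps}\lambda_0,a_0,M_0,0]+C$ is regular for all
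$\mu$. Its derivative with respect to $\log\mu$ at $\mu=1$ is
\begin{equation}\label{eq:What}
    \widehat W[\lambda,a,M]:=2\eps\sum_{n\ge0}(n+1)\,
    \cW_{0,n}[\lambda_0,a_0,M_0,0].
\end{equation}
This functional is therefore regular. It satisfies
$\delta\widehat W=0$, because each $\cW_{0,n}$ does.

Define $F$, $H$, $A_0$ and $T_0$ by \eqref{eq:FH} and \eqref{eq:AT},
with $W[\lambda]:=\widehat W[\lambda,0,0]$. For constant $\lambda$,
$v\in E$ and a symmetric matrix $w$, put also
$$
    m(w):=\partial_t\widehat W[\lambda,0,tw]\big|_{t=0},\qquad
    \av{y^2}H_1(v,w):=\partial_s\partial_t
    \widehat W[\lambda+s\,y\,v,0,t\,y\,w]\big|_{s=t=0}.
$$
All these tensors are regular. Consider the first variation of
$\widehat W$ at the constant source $(\lambda,0,0)$. By rotation
invariance, it equals $\av{f}\,m(w)$ when $M$ varies by $f(x)w$, and it
vanishes when $a$ varies.

We now expand the equation $\delta\widehat W=0$ to first order in $t$,
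along two families of sources.

Along $(\lambda,0,t\,y\,w)$, Lemma~\ref{lem:la} and \eqref{eq:dM} give
$$
    \delta\lambda=yB,\qquad\delta a=0,\qquad
    \delta M=t\bigl(|\nabla y|^2+y^2(\gamma_M-2)\bigr)w .
$$
By \eqref{eq:y} we obtain
$H_1(B,w)+m\bigl((d-2+\gamma_M)w\bigr)=0$. The endomorphism
$L:=d-2+\gamma_M$ has a regular inverse, so that
\begin{equation}\label{eq:m}
    m(w)=-H_1\bigl(B,L^{-1}w\bigr).
\end{equation}

Along $(\lambda+t\,y\,v,0,0)$, the contribution of $\delta\lambda$ is
given by Proposition~\ref{prop:key}. The other variations are
$$
    \delta a=t\,y\,\rho(v)\nabla y+O(t^2),\qquad
    \delta M=-t\,d\,y^2\kappa(v)+O(t^2).
$$
They are of first order in $t$, so they only meet the first variation
of $\widehat W$ at $(\lambda,0,0)$. The one of $a$ does not contribute,
and we get
\begin{equation}\label{eq:almost}
    \partial_vA_0=T_0(v,B)+d\cdot m\bigl(\kappa(v)\bigr).
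\end{equation}

Both $m$ and $\kappa$ are linear in $B$, by \eqref{eq:m} and
\eqref{eq:kappa}. The last term of \eqref{eq:almost} is thus
$Q(v,B,B)$, for the regular trilinear form
$$
    Q(v,u,u'):=2d\cdot H_1\bigl(u,\,L^{-1}\chi(u',U^{-1}v)\bigr).
$$
Lemma~\ref{lem:absorb} provides a regular symmetric form $T_1$,
vanishing at $\lambda=0$, such that
$$
    \partial_vA_0=(T_0+T_1)(v,B).
$$

It remains to evaluate $T_0$ at $\lambda=0$. When $a=M=0$, the bare
sources $a_0$ and $M_0$ have degree at least two in $\lambda$. Graphs
with a single vertex vanish. The quadratic part of $W$ therefore comes
only from the graph with two quartic vertices, with the factor $6\eps$
from \eqref{eq:What}. By \eqref{eq:melon}, the value of $T_0$ at
$\lambda=0$ is $6\eps\tau$ times the scalar product. Since $\tau$ has a
simple pole, $6\eps\tau$ is regular and nonzero at $\eps=0$. We may
take
$$
    A=\frac{d\cdot F+\partial_BF}{6\eps\tau},\qquad
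    T=\frac{F''-H+T_1}{6\eps\tau}.
$$
Every step was a contraction of indices along graphs, so the
coefficients do not depend on $N$.
\end{proof}

\section{Consequences for the renormalization group flow}
\label{sec:appl}

Formula \eqref{eq:grad} is covariant: $A$ and $T$ can be pulled back by
any regular change of coupling $\lambda\mapsto\lambda+O(\lambda^2)$.
The gradient property therefore holds in every scheme obtained from
minimal subtraction by such a change. The corollaries below apply to
$B$ near dimension four, and equally to $B=\beta$ in the long-range
models.

In most models of critical phenomena, symmetry removes the rotation
term. The question of Wallace and Zia then has a positive answer for
the usual beta-function.

\begin{cor}
Let $\Lambda\subset O(N)$ be a subgroup that preserves no nonzero
antisymmetric form on $\R^N$. On the space $E^\Lambda$ of invariant
couplings, $-2\eps\lambda+b$ is a gradient.
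\end{cor}

\begin{proof}
By equivariance, $B$ is tangent to $E^\Lambda$. For
$\lambda\in E^\Lambda$ the antisymmetric matrix $S_0(\lambda)$ is
invariant, hence zero. Restrict \eqref{eq:grad} to $E^\Lambda$.
\end{proof}

We turn to fixed points. Let $\mathbb P$ be the field of formal Puiseux
series in $\eps$ with real coefficients, ordered by $\eps>0$. It is
real closed.

\begin{cor}
Let $\lambda_*\in E\otimes\mathbb P$ be a zero of $B$ that vanishes at
$\eps=0$. The stability matrix $B'(\lambda_*)$ is diagonalizable over
$\mathbb P$. Its eigenvalues, the correction-to-scaling exponents, are
real to all orders in $\eps$.
\end{cor}

\begin{proof}
Differentiating \eqref{eq:grad} at $\lambda_*$ gives
$A''(v,u)=T(v,B'(u))$. Thus $B'(\lambda_*)$ is self-adjoint for the
form $T(\lambda_*)$, which is positive definite over $\mathbb P$. The
spectral theorem holds over any real closed field.
\end{proof}

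Finally, no computation at a finite loop order can distinguish the flow
from a true gradient flow.

\begin{cor}
For each $N$ and $n\ge1$ there is a real analytic family of
$O(N)$-equivariant vector fields $B_n$, defined near
$(\lambda,\eps)=(0,0)$, such that $B_n=B+O(\lambda^{n+1})$ and $B_n$ is
the gradient of an invariant function for a Riemannian metric. In
particular, $B_n$ has no nonconstant periodic orbit, even modulo
$O(N)$.
\end{cor}

\begin{proof}
Let $A_n$ and $T_n$ be the truncations of $A$ and $T$ at degree $n+1$
in $\lambda$. They involve finitely many holomorphic germs, and $T_n$
is positive definite near the origin. Define $B_n$ by
$\partial_vA_n=T_n(v,B_n)$. Then $B_n=B+O(\lambda^{n+1})$, and
$\partial_{B_n}A_n=T_n(B_n,B_n)$ is positive away from the zeros of
$B_n$.
\end{proof}

\end{document}
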